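# A Wiener Test for Equivalence of the Φ⁴₃ Field and the Free Field on Compact Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the compact subsets of the three-dimensional torus on which the Φ⁴₃ field is equivalent in law to the Gaussian free field. The two traces are equivalent when a series of Newtonian capacities converges. They are singular when it diverges, and the trace then determines the coupling constant. The criterion contains the known singularity on the torus and on planes, and it gives equivalence on every set of upper box dimension below two.

## 1. Introduction

The Φ⁴ measures are the basic examples of interacting Euclidean quantum fields (Simon (1974), Glimm and Jaffe (1973)). Each is a perturbation of the Gaussian free field, and one of the first questions about it is whether the two laws have the same null sets. When they do, every almost sure property of the free field passes to the interacting one, and the coupling constant cannot be read from a sample. The question also arises for the values of the field on a closed subset. These are the boundary data in the spatial Markov property (Nelson (1973)), and their law on a hyperplane defines the Hilbert space of the quantum theory.

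In two dimensions and finite volume, the Φ⁴ measure has a positive density with respect to the free field. In three dimensions the two measures are singular. Barashkov and Gubinelli (2021) gave a self-contained proof, and Hairer, Kusuoka and Nagoji (2024) obtained a sufficient condition for singularity in a class of stochastic PDEs on the torus. The phenomenon persists on a plane. Albeverio and Liang (2008) showed that the time-zero Φ⁴₃ measure is not equivalent to the free one. Barashkov and Gunaratnam (2025) constructed the singular boundary measure on flat two-dimensional tori and used it to prove a Markov property.

These results leave open which subsets detect the interaction. To our knowledge no criterion is available for general sets, and equivalence has not been proved for any set of positive capacity.

We answer this question for every compact set $A\subset\mathbb T^3$ and every coupling constant. The traces of the two fields on $A$ are equivalent if

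$$W(A)=\sum_{Q}\ell(Q)\,\operatorname{cap}(A\cap Q)<\infty ,$$

and singular otherwise. The sum runs over dyadic cubes, $\ell(Q)$ is the side length, and cap is Newtonian capacity. We work on the torus throughout and do not treat infinite volume.

The proof of equivalence builds on the time-shifted Girsanov method of Mattingly and Suidan (2005) and Mattingly, Romito and Su (2022). We add two ingredients to it. Capacitary cutoffs make the drift act only on what can be seen from $A$, and a martingale decomposition makes the costs of different scales orthogonal. The proof of singularity uses a quartic Wick statistic, as in Barashkov and Gubinelli (2021), here built from equilibrium measures of pieces of $A$. A quasi-additivity estimate for capacity shows that the two arguments leave no gap between them.

Section 2 recalls the Φ⁴₃ dynamics, defines traces, and collects Gaussian and capacitary estimates. Section 3 proves the two halves of the criterion. Section 4 evaluates it for surfaces, Cantor sets and Brownian paths.

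## 2. Preliminary

Let $\mathbb T^3=(\mathbb R/\mathbb Z)^3$, $L=1-\Delta$ and $P_t=e^{-tL}$. Write $p(t,x)$ for the kernel of $P_t$, with $p=0$ for $t\le 0$, and put $G(t,x)=\int_{|t|}^\infty p(u,x)\,du$. Thus $G(0,\cdot)$ is the kernel of $L^{-1}$. For $z=(t,x)$ let $\|z\|=|t|^{1/2}+|x|$, where $|x|$ is the distance to $0$ on the torus. The usual heat kernel bounds give

$$0\le G(z)\lesssim\|z\|^{-1},\qquad p(z)\lesssim (|t|^{1/2}\wedge 1)\|z\|^{-4}\le\|z\|^{-3},\qquad |\nabla_x p(z)|\lesssim\|z\|^{-4}. \tag{2.1}$$

Implied constants never depend on scales, cubes or points. We write $\|\cdot\|_q$ for the norm of $L^q(\mathbf P)$. Wick's formula and the equivalence of moments on a fixed Wiener chaos are used freely (Janson (1997)).

Let $\xi$ be space-time white noise on $\mathbb R\times\mathbb T^3$, with filtration $(\mathcal F_t)$. Let $Z$ be the stationary solution of $(\partial_t+L)Z=\sqrt2\,\xi$. Its covariance is $G$, and the law $\gamma$ of $Z(t)$ is the Gaussian free field. For $\lambda>0$ and $m\in\mathbb R$, the Φ⁴₃ equation is the limit as $\delta\to0$ of

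$$(\partial_t+L)\phi=-\lambda\phi^3+(c_\delta(\lambda)+m)\phi+\sqrt2\,\xi_\delta , \tag{2.2}$$

where $\xi_\delta$ is a mollification and $c_\delta(\lambda)$ is the usual divergent constant. Fix $\eta\in(-2/3,-1/2)$, and let $\mathcal X$ be the closure of the smooth functions in the Besov–Hölder space $\mathcal C^\eta$. We use two known facts.

**(F1)** The limit exists for all times and all initial values in $\mathcal X$, and it is a Markov process (Hairer (2014), Catellier and Chouk (2018), Mourrat and Weber (2017)).

**(F2)** This process is strong Feller (Hairer and Mattingly (2018)). It has a unique invariant probability measure $\mu=\mu^{\lambda,m}$, which has full support in $\mathcal X$, and from any initial value its law converges to $\mu$ (Hairer and Schönbauer (2022)).

The measure $\mu$ is the Φ⁴₃ measure; see Hairer and Matetski (2018) for its relation to the lattice construction. From now on, $\phi$ denotes the solution with initial value $\phi(0)=Z(0)$. This one process detects all null sets of $\mu$.

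**Lemma 2.1.** *Let $E\subset\mathcal X$ be a Borel set. If $\mu(E)=0$, then $\mathbf P(\phi(t)\in E)=0$ for every $t>0$. Moreover, $\mathbf P(\phi(t)\in E)\to\mu(E)$ as $t\to\infty$.*

*Proof.* Let $\Pi_t$ be the transition kernel. The function $\Pi_t(\cdot,E)$ is continuous and has $\mu$-integral $\mu(E)$. If $\mu(E)=0$, it vanishes on the support of $\mu$, which is $\mathcal X$. The second claim follows from $\mathbf P(\phi(t)\in E)=\mathbf E\,\Pi_1(\phi(t-1),E)$ and (F2). ∎

The leading non-Gaussian part of $\phi$ is described by the fields

$$\Psi(t)=\int_{-\infty}^tP_{t-s}{:}Z^3{:}(s)\,ds,\qquad \Psi^0(t)=\Psi(t)-P_t\Psi(0).$$

Both are continuous functions (Mourrat, Weber and Xu (2017)). The next lemma is a standard consequence of the solution theory. We indicate its derivation because we need it up to time zero.

**Lemma 2.2.** *We have $\phi=Z-\lambda\Psi^0+v$, where $v$ is adapted and $v(0)=0$. Almost surely, $v$ is Hölder continuous of order $3/4$ for the parabolic distance on $[0,T]\times\mathbb T^3$, for every $T>0$.*

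*Proof.* We use the notation and numbering of Hairer (2014), with $\kappa>0$ small. Let $\mathbf Z$ be $\mathcal I(\Xi)$ plus the Taylor lift of a smooth function, chosen so that $\mathcal R\mathbf Z=Z$. By Theorem 7.8, near time zero $\phi=\mathcal R(\mathbf Z+U)$, where $U\in\mathcal D^{1+3\kappa,1/4}$ solves

$$U=\mathcal P\mathbf 1_{t>0}\big[-\lambda(\mathbf Z+U)^3+m(\mathbf Z+U)\big].$$

Here $\mathcal P$ is the lift of convolution with $p$.

By Proposition 6.12, every term in the bracket other than $-\lambda\mathbf Z^3$ has regularity and singular exponent at least $-1-2\kappa$. By Proposition 6.16, $V=U+\lambda\mathcal P\mathbf 1_{t>0}\mathbf Z^3$ therefore lies in $\mathcal D^{1+3\kappa,1-2\kappa}$, and its non-polynomial components have degree at least $1-2\kappa$. It also vanishes for $t<0$. Hence $\mathcal RV$ is Hölder of order $1-2\kappa$ up to $t=0$ and vanishes there (Proposition 3.28 and Lemma 6.5).

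Finally, $\mathcal R\mathbf Z^3={:}Z^3{:}+cZ$ for a finite constant $c$, and $\int_0^tP_{t-s}Z(s)\,ds$ is Hölder of order $3/4$. Away from time zero the same regularity holds for as long as the solution exists, hence for all times by (F1). ∎

The lemma can also be read from the representation of $\phi$ in Jagannath and Perkowski (2023, Sections 2 and 3).

We now define the values of the field on a compact set $A$. Let $\mathfrak M(A)$ be the space of finite signed measures $\nu$ supported in $A$ with $\iint G(0,x-y)\,|\nu|(dx)|\nu|(dy)<\infty$. Such a measure belongs to $H^{-1}$, so $\langle P_\varepsilon f,\nu\rangle$ converges in $L^2(\gamma)$ as $\varepsilon\to0$.

For each $\nu$, fix a sequence $\varepsilon_j\to0$ along which the convergence holds $\gamma$-almost everywhere. Define $\langle f,\nu\rangle$ as the limit along this sequence when it exists, and as $0$ otherwise. The limit is linear in $f$. It equals $\int f\,d\nu$ for continuous $f$, and it equals the duality pairing for $f\in H^1$. Since $\phi(t)-Z(t)$ is continuous, Lemma 2.1 shows that the limit exists $\mu$-almost everywhere. The choice of sequence matters only on null sets of $\gamma$ and $\mu$.

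**Definition 2.1.** The *trace* of $f\in\mathcal X$ on $A$ is the family $(\langle f,\nu\rangle)_{\nu\in\mathfrak M(A)}$. Its laws under $\mu$ and $\gamma$, on $\mathbb R^{\mathfrak M(A)}$ with the product σ-field, are denoted by $\mu_A$ and $\gamma_A$.

The following two lemmas give the estimates we need for the cubic term. For a kernel $h$ on $\mathbb R\times\mathbb T^3$, put $\Gamma(h)=\int h(z)\,{:}Z^3{:}(z)\,dz$. In particular $\Psi(z)=\Gamma(p(z-\cdot))$.

**Lemma 2.3.** *Let $r>0$ and $z_0\in\mathbb R\times\mathbb T^3$.*

*(i) If $|h(z)|\le\|z-z_0\|^{-3}\mathbf 1_{\|z-z_0\|\le r}$, then $\|\Gamma(h)\|_2\lesssim r^{1/2}$.*

*(ii) If $|h(z)|\le\|z-z_0\|^{-4}\mathbf 1_{\|z-z_0\|\ge r}$, then $\|\Gamma(h)\|_2\lesssim r^{-1/2}$.*

*Proof.* We have $\mathbf E\,\Gamma(h)^2=6\iint h(z)h(z')G(z-z')^3\,dz\,dz'$. A parabolic ball of radius $\rho$ has volume $\lesssim\rho^5$, and the integral of $G(z-\cdot)^3$ over it is $\lesssim\rho^2$. So a kernel supported in such a ball satisfies $\|\Gamma(h)\|_2\lesssim\rho^{7/2}\sup|h|$. Sum this bound over dyadic shells around $z_0$. ∎

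**Lemma 2.4.** *Let $0<t<T$, $\tau=T-t$ and $M=\mathbf E[\Psi^0(T)\mid\mathcal F_t]$. Then $M$ is a smooth function on $\mathbb T^3$. Uniformly in $x$, $t$ and $T$,*

$$\|\Psi^0(T,x)\|_2\lesssim T^{1/4},\qquad \|\Psi^0(T,x)-M(x)\|_2\lesssim\tau^{1/4},\qquad\|\nabla M(x)\|_2\lesssim\tau^{-1/4}.$$

*Proof.* Write $\Psi^0(T)=\int_0^TP_{T-s}{:}Z^3{:}(s)\,ds$. By (2.1), the kernel of the part $s>t$ is $\lesssim\|(T,x)-z\|^{-3}$ and also $\lesssim\tau^{1/2}\|(T,x)-z\|^{-4}$. Lemma 2.3 with $r=\tau^{1/2}$ bounds its norm by $C\tau^{1/4}$. The part $s\le t$ is $\mathcal F_t$-measurable, so the second estimate follows. The same computation with $t=0$ gives the first.

For the gradient, split the integral at $t'=T-\tau/2$. The part $s\le t'$ is smooth. Its gradient has norm $\lesssim\tau^{-1/4}$ by (2.1) and Lemma 2.3(ii), and conditioning does not increase this norm.

For $s>t'$, the conditional expectation of ${:}Z^3{:}(s)$ is the Wick cube of the smooth Gaussian field $\tilde Z=P_{s-t}Z(t)$. This field satisfies $\|\tilde Z(y)\|_2\lesssim\tau^{-1/4}$ and $\|\nabla\tilde Z(y)\|_2\lesssim\tau^{-3/4}$. Hence $\|\nabla{:}\tilde Z^3{:}(y)\|_2\lesssim\tau^{-5/4}$. Integrating over $t'<s<T$ gives $C\tau^{-1/4}$. ∎

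We turn to capacity. For $k\ge3$, let $\mathcal D_k$ be the family of closed dyadic cubes in $\mathbb T^3$ of side $\ell=2^{-k}$. We identify the concentric cube $3Q$ with a cube in $\mathbb R^3$. Fix a smooth function $0\le\chi_Q\le1$, supported in $3Q$ and equal to $1$ on $2Q$, whose derivatives of order $j\le 2$ are $\lesssim\ell^{-j}$.

For compact $E\subset Q$, let $\operatorname{cap}(E)$ be the largest mass of a positive measure $\sigma$ on $E$ such that $\int|x-y|^{-1}\sigma(dy)\le1$ for all $x$. The maximizer is the equilibrium measure of $E$. We use the following classical facts (Landkof (1972)):

- $\operatorname{cap}(E)\le\ell$;
- $4\pi\operatorname{cap}(E)$ is the infimum of $\int|\nabla u|^2$ over $u\in C_c^\infty(\mathbb R^3)$ with $u\ge1$ on $E$;
- $1/\operatorname{cap}(E)$ is the least Newtonian energy of a probability measure on $E$.

Put

$$W_k=2^{-k}\sum_{Q\in\mathcal D_k}\operatorname{cap}(A\cap Q),\qquad W(A)=\sum_{k\ge3}W_k, \tag{2.3}$$

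and write $|f|_k^2=\int_{\mathbb T^3}(|\nabla f|^2+4^kf^2)$.

**Lemma 2.5.** *For each $k\ge3$ there is a Lipschitz function $e_k$, equal to $1$ on $A$, with $|e_k|_k^2\lesssim2^kW_k+1$.*

*Proof.* For $Q\in\mathcal D_k$, choose $u\ge1$ on $A\cap Q$ with $\int|\nabla u|^2\le4\pi\operatorname{cap}(A\cap Q)+8^{-k}$. Put $e_Q=\chi_Q\min(u_+,1)$. The Hölder and Sobolev inequalities give $4^k\int_{3Q}u^2\lesssim\int|\nabla u|^2$. Hence $|e_Q|_k^2\lesssim\operatorname{cap}(A\cap Q)+8^{-k}$. Take $e_k=\max_Qe_Q$. ∎

Call a cube $Q$ *thick* if $\operatorname{cap}(A\cap Q)\ge c_0\ell(Q)$, where $c_0=2^{-21}$. Let $F_k$ be $4^{-k}$ times the number of thick cubes in $\mathcal D_k$. The last lemma of this section shows that the thick cubes alone decide whether (2.3) converges. It rests on quasi-additivity of capacity; compare Aikawa (1991).

**Lemma 2.6.** *We have $W_{k+5}\le\frac12W_k+32F_k$. Consequently, $W(A)=\infty$ implies $\sum_kF_k=\infty$.*

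*Proof.* Divide $Q\in\mathcal D_k$ into $2^{15}$ cubes $Q'$ of side $\ell'=\ell/32$. If $Q$ is thick, these contribute at most $2^{15}\ell'^2=32\ell^2$ to $W_{k+5}$.

Suppose that $Q$ is not thick. Sort the cubes $Q'$ into eight classes according to the parities of their coordinates. Two cubes in one class are at distance at least $\ell'$. Let $\sigma$ be the sum of the equilibrium measures of the sets $A\cap Q'$ in one class. Any point is at distance less than $\ell'/2$ from at most one of these cubes. So the potential of $\sigma$ is at most

$$1+\frac2{\ell'}\,2^{15}c_0\ell=2 .$$

The mass of $\sigma$ is therefore at most $2\operatorname{cap}(A\cap Q)$. Adding the eight classes gives

$$\ell'\sum_{Q'}\operatorname{cap}(A\cap Q')\le\tfrac12\,\ell\operatorname{cap}(A\cap Q).$$

This proves the inequality. Summing it over $k$ gives $W(A)\le2(W_3+\dots+W_7)+64\sum_kF_k$. ∎

## 3. Main Results

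We begin with the convergent case. Our first result says that, as far as the trace on $A$ is concerned, the nonlinearity can be replaced by a square integrable adapted force.

**Proposition 3.1.** *Suppose that $W(A)<\infty$, and let $T=4^{-n}$ with $n\in\mathbb Z$. There is a progressively measurable process $g=g^{(n)}$, almost surely in $L^2([0,T]\times\mathbb T^3)$, such that $y=\int_0^TP_{T-s}g(s)\,ds$ satisfies*

$$\langle\phi(T),\nu\rangle=\langle Z(T)+y,\nu\rangle\quad\text{a.s., for every }\nu\in\mathfrak M(A). \tag{3.1}$$

*Moreover, $\|g^{(n)}\|_{L^2}\to0$ in probability as $n\to\infty$.*

*Proof.* For $k\ge n$ put $t_k=T-4^{-k}$, so that $t_n=0$. Set

$$M_n=0,\qquad M_k=\mathbf E[\Psi^0(T)\mid\mathcal F_{t_k}]\ \ (k>n),\qquad v_k=P_{4^{-k}}v(t_k).$$

Note that $v_n=0$. For $k>n$, the differences $D_k=M_k-M_{k-1}$ and $d_k=v_k-v_{k-1}$ are smooth and $\mathcal F_{t_k}$-measurable.

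Let $K$ be the parabolic Hölder norm of $v$ of order $3/4$ on $[0,T\vee1]\times\mathbb T^3$. Lemmas 2.4 and 2.2 give, for $k>n$ with $k\ge3$,

$$\|D_k(x)\|_2+2^{-k}\|\nabla D_k(x)\|_2\lesssim2^{-k/2},\qquad |d_k|+2^{-k}|\nabla d_k|\lesssim K2^{-3k/4}. \tag{3.2}$$

For $f\in H^1$, define the force

$$(R_kf)(s)=\mathbf 1_{(t_k,T]}(s)\,2L\,(1-P_{2\cdot4^{-k}})^{-1}P_{T-s}f .$$

The spectral theorem and the inequality $a/(1-e^{-a})\le1+a$ give

$$\int_0^TP_{T-s}(R_kf)(s)\,ds=f,\qquad\|R_kf\|_{L^2}^2\le\langle f,(2L+4^k)f\rangle . \tag{3.3}$$

For $k\ge 3$ the last expression is $\lesssim|f|_k^2$. Take $e_k$ from Lemma 2.5, put $e_k=1$ for $k<3$, and define

$$g=-\lambda\sum_{k>n}R_k(e_kD_k)+\sum_{k>n}R_k(e_kd_k).$$

The terms of index $k$ vanish up to time $t_k$, so $g$ is progressively measurable. The finitely many terms with $k<3$ belong to $L^2$. For the others we use

$$|e_kf|_k^2\lesssim\int(|\nabla e_k|^2+4^ke_k^2)\,(f^2+4^{-k}|\nabla f|^2).$$

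The sequence $(W_k)$ is bounded. Hence (3.2), (3.3) and Lemma 2.5 yield

$$\mathbf E\|R_k(e_kD_k)\|_{L^2}^2\lesssim W_k+2^{-k},\qquad\|R_k(e_kd_k)\|_{L^2}\lesssim K2^{-k/4}.$$

The second series in $g$ thus converges absolutely.

In the first series, each term is a deterministic linear image of $D_k$, and $\mathbf E[D_k\mid\mathcal F_{t_{k-1}}]=0$ for $k>n+1$. Its terms are therefore orthogonal in $L^2(\mathbf P;L^2)$, and the series converges. For $n\ge2$, its squared norm is $\lesssim\sum_{k>n}(W_k+2^{-k})$. This proves both claims about the size of $g$.

The map $g\mapsto y$ is bounded from $L^2$ to $H^1$. By (3.3), $y=\sum_{k>n}e_k(-\lambda D_k+d_k)$, with convergence in $H^1$ in probability. Each summand is continuous, and $e_k=1$ on $A$. Consequently, with the limit taken in probability,

$$\langle y,\nu\rangle=\lim_{k\to\infty}\int(-\lambda M_k+v_k)\,d\nu=\int\big(-\lambda\Psi^0(T)+v(T)\big)\,d\nu .$$

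By Lemma 2.2, this is (3.1). ∎

Large values of $T$ now give one direction of absolute continuity, and small values give the other.

**Theorem 3.1.** *If $W(A)<\infty$, then $\mu_A$ and $\gamma_A$ are equivalent.*

*Proof.* Let $T=4^{-n}$, and let $\rho_n$ be the law of the trace of $\phi(T)$ on $A$. Every event in the product σ-field involves only countably many coordinates. So, by (3.1), $\rho_n$ is also the law of the trace of $Z(T)+y$.

For $a>0$, stop the force $g$ when its accumulated $L^2$ norm reaches $a$, and let $y^a$ be the corresponding version of $y$. Girsanov's theorem gives a measure $\mathbf Q$, equivalent to $\mathbf P$, under which $Z(T)+y^a$ has law $\gamma$. The relative entropy of $\mathbf P$ with respect to $\mathbf Q$ is at most $a^2/4$. Also, $y^a=y$ on the event $\{\|g\|_{L^2}<a\}$.

Letting $a\to\infty$ shows that $\rho_n\ll\gamma_A$. Pinsker's inequality gives

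$$\sup_E|\rho_n(E)-\gamma_A(E)|\le a+\mathbf P(\|g^{(n)}\|_{L^2}\ge a)\qquad\text{for every }a>0 .$$

Hence $\rho_n\to\gamma_A$ in total variation as $n\to+\infty$.

If $\gamma_A(E)=0$, then $\rho_n(E)=0$ for all $n$. Letting $n\to-\infty$ and using Lemma 2.1, we get $\mu_A(E)=0$.

If $\mu_A(E)=0$, then $\rho_n(E)=0$ for all $n$ by Lemma 2.1. Letting $n\to+\infty$, we get $\gamma_A(E)=0$. ∎

We pass to the case $W(A)=\infty$. For each $k$, let $\mathcal Q_k$ consist of all thick cubes of $\mathcal D_k$ if there are at most $4^k$ of them, and of any $4^k$ of them otherwise. By Lemma 2.6,

$$\#\mathcal Q_k\le4^k,\qquad\sum_k4^{-k}\#\mathcal Q_k=\sum_k\min(F_k,1)=\infty . \tag{3.4}$$

The next lemma attaches a test measure to each of these cubes.

**Lemma 3.1.** *For each $Q\in\mathcal Q_k$ there is a measure $\nu_Q\in\mathfrak M(A\cap Q)$ of total mass zero with the following properties.*

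*(i) We have $|\nu_Q|(Q)\le\ell^{1/2}$ and $\sup_{t,y}\int G(t,y-x)\,|\nu_Q|(dx)\lesssim\ell^{-1/2}$. In particular, $s_Q^2:=\langle L^{-1}\nu_Q,\nu_Q\rangle\lesssim1$.*

*(ii) We have $\kappa_Q:=\int(L^{-1}\nu_Q)^4\gtrsim\ell$.*

*(iii) For every $f\in H^1$, $\sum_{Q\in\mathcal Q_k}\langle f,\nu_Q\rangle^2\lesssim\|f\|_{H^1}^2$.*

*Proof.* Let $\sigma$ be the equilibrium measure of $A\cap Q$, normalized to have mass one, and let $b$ be its barycentre. The potential of $\sigma$ is at most $1/(c_0\ell)$. So the ball of radius $c_0\ell/2$ about $b$ has mass at most $1/2$. It follows that some coordinate $i$ satisfies $\int(x_i-b_i)^2\,d\sigma\ge c_0^2\ell^2/24$. Define

$$\nu_Q=\ell^{-1/2}(x_i-b_i)\,\sigma .$$

This measure has total mass zero, and $|\nu_Q|\le\ell^{1/2}\sigma$. Together with (2.1), this gives (i).

For (ii), take $f=(x_i-b_i)\chi_Q$. Then $\langle f,\nu_Q\rangle\gtrsim\ell^{3/2}$ and $\|Lf\|_{L^{4/3}}\lesssim\ell^{5/4}$. Hölder's inequality applied to $\langle f,\nu_Q\rangle=\int(Lf)(L^{-1}\nu_Q)$ gives $\kappa_Q^{1/4}\gtrsim\ell^{1/4}$.

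For (iii), let $\bar f$ be the mean of $f$ on $3Q$. By (i) and the Poincaré inequality,

$$|\langle f,\nu_Q\rangle|=|\langle\chi_Q(f-\bar f),\nu_Q\rangle|\lesssim\|\chi_Q(f-\bar f)\|_{H^1}\lesssim\|\nabla f\|_{L^2(3Q)} .$$

The cubes $3Q$ have bounded overlap, so we may square and sum. ∎

Fix $T>0$, and put

$$X_Q=\langle Z(T),\nu_Q\rangle,\qquad Y_Q=\int\Psi(T)\,d\nu_Q .$$

The variable $X_Q$ has variance $s_Q^2$. Let $H_j^Q$ be the monic Hermite polynomial of degree $j$ for this variance. For example, $H_4^Q(x)=x^4-6s_Q^2x^2+3s_Q^4$. The interaction will be detected through the products $U_Q=H_3^Q(X_Q)Y_Q$.

**Lemma 3.2.** *For $Q\in\mathcal Q_k$ we have $\|Y_Q\|_2\lesssim\ell$ and $\mathbf EU_Q=\frac32\kappa_Q$. Moreover,*

$$\Big\|\sum_{Q\in\mathcal Q_k}\ell\,(U_Q-\mathbf EU_Q)\Big\|_2\lesssim\ell^{1/8}. \tag{3.5}$$

*Proof.* Let $x_Q$ be the centre of $Q$, and put $z_Q=(T,x_Q)$. Since $\nu_Q$ has mass zero, $Y_Q=\Gamma(h_Q)$ with

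$$h_Q(z)=\int\big[p((T,x)-z)-p(z_Q-z)\big]\,\nu_Q(dx).$$

For $\|z-z_Q\|\ge4\ell$, (2.1) gives $|h_Q(z)|\lesssim\ell^{3/2}\|z-z_Q\|^{-4}$, and Lemma 2.3(ii) applies. On the remaining region we apply Lemma 2.3(i) to each of the two heat kernels and integrate against $|\nu_Q|$. Both parts have norm $\lesssim\ell$, so $\|Y_Q\|_2\lesssim\ell$.

To compute the mean, put $u_s=P_sL^{-1}\nu_Q$. For $s>0$,

$$\mathbf E[X_QZ(T-s,y)]=u_s(y),\qquad h_Q(T-s,y)=-\partial_su_s(y).$$

Therefore

$$\mathbf EU_Q=6\int_0^\infty\!\!\int(-\partial_su_s)\,u_s^3\,dy\,ds=\frac32\int u_0^4=\frac32\kappa_Q .$$

For (3.5), let $h_Q'$ be the restriction of $h_Q$ to $\|z-z_Q\|\le4\ell^{3/4}$, and put $U'_Q=H_3^Q(X_Q)\Gamma(h'_Q)$. The bounds above give

$$\|U_Q-U_Q'\|_2\lesssim\ell^{9/8},\qquad\|U_Q'\|_2\lesssim\ell,\qquad\int|h_Q'|\lesssim\ell^{1/2}(\ell^2+\ell\cdot\ell^{3/4})\lesssim\ell^{9/4}.$$

Since $\#\mathcal Q_k\le\ell^{-2}$, replacing $U_Q$ by $U'_Q$ changes the left side of (3.5) by $O(\ell^{1/8})$. It remains to bound

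$$\ell^2\sum_{Q,Q'\in\mathcal Q_k}|\operatorname{Cov}(U'_Q,U'_{Q'})|. \tag{3.6}$$

There are $O(\ell^{-2}\ell^{-3/2})$ pairs with $|x_Q-x_{Q'}|<20\ell^{1/2}$. Each covariance is $O(\ell^2)$, so these pairs contribute $O(\ell^{1/2})$.

For any other pair, the spatial supports of $\nu_Q$ and $h'_Q$ are at distance at least $\ell^{1/2}$ from those of $\nu_{Q'}$ and $h'_{Q'}$. Wick's formula expresses the covariance as the integral of $h'_Q(z)h'_{Q'}(z')$ against a sum over pairings of twelve factors. There are three copies each of $X_Q$, $Z(z)$, $X_{Q'}$ and $Z(z')$. No pair lies within one Wick power. At least one pair joins $Q$ to $Q'$, and by parity at least two do.

Give weight $1$ to each factor $X$ and weight $\ell^{-1/2}$ to each factor $Z$. By Lemma 3.1(i), a pair belonging to one cube has covariance at most a constant times the product of its weights. By (2.1) and the separation, a pair joining the two cubes satisfies the same bound with an extra factor $\ell^{1/2}$. Hence

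$$|\operatorname{Cov}(U'_Q,U'_{Q'})|\lesssim(\ell^{9/4})^2\,\ell^{-3}\,\ell=\ell^{5/2}.$$

There are at most $\ell^{-4}$ pairs, so they too contribute $O(\ell^{1/2})$ to (3.6). This proves (3.5). ∎

We can now recover the coupling constant from the trace.

**Theorem 3.2.** *Suppose that $W(A)=\infty$. There is a measurable function $\Lambda$ on $\mathbb R^{\mathfrak M(A)}$, depending only on $A$, such that for all $\lambda>0$ and $m\in\mathbb R$,*

$$\Lambda=\lambda\qquad\mu_A^{\lambda,m}\text{-almost everywhere.}$$

*For each $\lambda>0$, the event $\{\Lambda=\lambda\}$ is null for every centred Gaussian measure on $\mathbb R^{\mathfrak M(A)}$.*

*Proof.* Define

$$S_N(f)=\sum_{k\le N}\sum_{Q\in\mathcal Q_k}\ell(Q)H_4^Q(\langle f,\nu_Q\rangle),\qquad B_N=\sum_{k\le N}\sum_{Q\in\mathcal Q_k}\ell(Q)\kappa_Q .$$

Both depend only on $A$, and $S_N$ is a polynomial in the trace. By Lemma 3.1(ii) and (3.4),

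$$B_N\gtrsim\sum_{k\le N}4^{-k}\#\mathcal Q_k\to\infty .$$

Choose increasing $N_j$ with $B_{N_j}\ge j^2$. Let $\Lambda=-\lim_jS_{N_j}/(6B_{N_j})$ when the limit exists, and let $\Lambda=0$ otherwise.

Fix $T>0$. By Lemma 2.2, $\phi(T)=Z(T)-\lambda\Psi(T)+\tilde v$, where $\tilde v=v(T)+\lambda P_T\Psi(0)\in C^{3/4}(\mathbb T^3)$. Put $V_Q=\int\tilde v\,d\nu_Q$ and $\delta_Q=-\lambda Y_Q+V_Q$. Then

$$H_4^Q(\langle\phi(T),\nu_Q\rangle)=H_4^Q(X_Q)-4\lambda U_Q+r_Q,$$

where

$$r_Q=4H_3^Q(X_Q)V_Q+6H_2^Q(X_Q)\delta_Q^2+4X_Q\delta_Q^3+\delta_Q^4 .$$

We treat the three terms in turn.

*The Gaussian term.* Let $c_{QQ'}=\mathbf EX_QX_{Q'}=\langle L^{-1}\nu_Q,\nu_{Q'}\rangle$. These numbers are bounded. Lemma 3.1(iii) with $f=L^{-1}\nu_Q$ gives $\sum_{Q'\in\mathcal Q_{k'}}c_{QQ'}^4\lesssim1$ for every $k'$. Ordering each pair so that $Q'$ is the smaller cube, we obtain

$$\|S_N(Z(T))\|_2^2=24\sum_{Q,Q'}\ell(Q)\ell(Q')c_{QQ'}^4\lesssim\sum_{k\le N}\sum_{Q\in\mathcal Q_k}2^{-k}\sum_{k'\ge k}2^{-k'}\lesssim B_N .$$

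Hence $S_{N_j}(Z(T))/B_{N_j}\to0$ almost surely.

*The cross term.* By Lemma 3.2, the sum of $-4\lambda\ell(Q)U_Q$ over the levels $k\le N$ has mean $-6\lambda B_N$. By (3.5), its difference from this mean converges almost surely as $N\to\infty$.

*The remainder.* Since $\nu_Q$ has mass zero, $|V_Q|\lesssim\|\tilde v\|_{C^{3/4}}\,\ell^{5/4}$. Let $\Omega_a=\{\|\tilde v\|_{C^{3/4}}\le a\}$. The moment bounds for $X_Q$ and $Y_Q$ give $\mathbf E[|r_Q|;\Omega_a]\le C_{a,\lambda}\,\ell^{5/4}$. So the level $k$ contributes at most $C_{a,\lambda}2^{-k/4}$ to $\mathbf E[\sum_Q\ell(Q)|r_Q|;\Omega_a]$. Letting $a\to\infty$, we see that $\sum_Q\ell(Q)r_Q$ converges almost surely.

Thus $\Lambda=\lambda$ almost surely on the trace of $\phi(T)$, for every $T>0$. Lemma 2.1 gives the first assertion.

Now let $\gamma'$ be a centred Gaussian measure. If a coordinate has variance $s^2$ under $\gamma'$, the mean of $H_4^Q$ at that coordinate is $3(s^2-s_Q^2)^2\ge0$. So the quartic polynomial $q_j=S_{N_j}/B_{N_j}+6\lambda$ satisfies $\|q_j\|_{L^2(\gamma')}\ge6\lambda$.

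The inequality of Carbery and Wright (2001) states that a nonzero polynomial $q$ of degree at most four in jointly Gaussian variables satisfies $\mathbf P(|q|\le\varepsilon\|q\|_2)\le C\varepsilon^{1/4}$, with an absolute constant $C$. By Fatou's lemma,

$$\gamma'(\Lambda=\lambda)\le\liminf_j\gamma'(|q_j|\le6\lambda\varepsilon)\le C\varepsilon^{1/4}$$

for every $\varepsilon>0$. This proves the second assertion. ∎

Theorems 3.1 and 3.2 combine into the main theorem of the paper.

**Theorem 3.3.** *Let $A\subset\mathbb T^3$ be compact, $\lambda>0$ and $m\in\mathbb R$. The traces on $A$ of the Φ⁴₃ field and the Gaussian free field are either equivalent or singular in law. They are equivalent if and only if*

$$\sum_{k\ge3}2^{-k}\sum_{Q\in\mathcal D_k}\operatorname{cap}(A\cap Q)<\infty .$$

*If the series converges, all the measures $\mu_A^{\lambda,m}$ are mutually equivalent. If it diverges, each is singular to every centred Gaussian measure, and measures with different values of $\lambda$ are mutually singular.*

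**Remark 3.1.** The criterion does not depend on $\lambda$ or $m$. In statistical terms, the coupling constant can be estimated consistently from one sample of the field on $A$ exactly when $W(A)=\infty$.

## 4. Application

We now evaluate the criterion for several classes of sets. Let $n_k$ be the number of cubes in $\mathcal D_k$ that meet $A$. For a probability measure $\sigma$ on $A$, put

$$J_k(\sigma)=\iint_{|x-y|\le2^{1-k}}\frac{\sigma(dx)\,\sigma(dy)}{|x-y|}.$$

**Lemma 4.1.** *We have $2^{-k}/J_k(\sigma)\le W_k\le4^{-k}n_k$.*

*Proof.* The upper bound follows from $\operatorname{cap}(A\cap Q)\le\ell$.

For the lower bound, we may assume that $J_k(\sigma)<\infty$. Let $a_Q$ and $I_Q$ be the mass and the energy of the restriction of $\sigma$ to the half-open version of $Q$. When $a_Q>0$, we have $\operatorname{cap}(A\cap Q)\ge a_Q^2/I_Q$. Since $\sum a_Q=1$ and $\sum I_Q\le J_k(\sigma)$, the Cauchy–Schwarz inequality completes the proof. ∎

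The first consequence is that the critical dimension is two. Recall that $A$ is Ahlfors $s$-regular if it carries a measure giving mass comparable to $r^s$ to every ball of radius $r\le\operatorname{diam}A$ centred in $A$.

**Theorem 4.1.** *(i) If $A$ has upper box dimension less than two, then $\mu_A$ and $\gamma_A$ are equivalent.*

*(ii) If $A$ has positive two-dimensional Hausdorff measure, then they are singular.*

*(iii) If $A$ is Ahlfors $s$-regular, they are equivalent for $s<2$ and singular for $s\ge2$.*

*Proof.* In case (i), $4^{-k}n_k$ decays geometrically. In case (ii), Frostman's lemma (Mattila (1995), Theorem 8.8) gives a probability measure $\sigma$ on $A$ with $\sigma(B(x,r))\lesssim r^2$. Then $J_k(\sigma)\lesssim2^{-k}$, so $W_k\gtrsim1$. Part (iii) follows from (i) and (ii). ∎

Part (ii) covers the torus, planes, and every piece of a Lipschitz surface. Part (i) has content as soon as $A$ has positive capacity, for example when its Hausdorff dimension exceeds one.

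Dimension alone does not settle the question. For $a>0$, let $A_a$ be the planar four-corner Cantor set whose generation $j\ge0$ consists of $4^j$ squares of side $r_j=2^{-j-3}(j+1)^{-a}$. We place it in a coordinate plane of $\mathbb T^3$. It has Hausdorff dimension two and area zero.

**Theorem 4.2.** *(i) The traces on $A_a$ are equivalent if $a>1/2$ and singular if $a\le1/2$.*

*(ii) For almost every Brownian path $B$ in $\mathbb T^3$, the traces on the fixed set $B([0,1])$ are singular.*

*(iii) For each $s\in(1,2)$ there is a compact set of Hausdorff and packing dimension $s$ on which the traces are singular.*

*Proof.* (i) Let $\sigma$ give mass $4^{-j}$ to each square of generation $j$. Then $\sigma(B(x,r_j))\lesssim4^{-j}$. Suppose that $r_{j+1}<2^{-k}\le r_j$. We have $n_k\lesssim4^j$ and

$$J_k(\sigma)\lesssim\sum_{i\ge j}\frac{4^{-i}}{r_{i+1}}\lesssim\frac{4^{-j}}{r_j},$$

with constants depending on $a$. Lemma 4.1 gives $W_k\asymp4^jr_j^2\asymp(j+1)^{-2a}$. Each $j$ corresponds to at least one and at most a bounded number of values of $k$. So $W(A_a)<\infty$ exactly when $a>1/2$.

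(ii) Let $\sigma$ be the occupation measure of the path. The Brownian transition density, integrated over $[0,1]$, is $\lesssim|x|^{-1}$. Hence

$$\mathbf EJ_k(\sigma)\lesssim\int_{|x|\le2^{1-k}}|x|^{-2}\,dx\lesssim2^{-k}.$$

By Fatou's lemma, $\liminf_k2^kJ_k(\sigma)<\infty$ almost surely. By Lemma 4.1, $W_k$ then does not tend to zero.

(iii) Let $C\subset[0,1]^3$ be a compact Ahlfors $s$-regular set. It has positive capacity. For each $j\ge3$, divide the cube $[2^{-j},2^{1-j}]^3$ into its $4^{3j}$ subcubes from $\mathcal D_{3j}$, and place a scaled copy of $C$ in each. Let $A$ be the union of all these copies and the origin. This set is compact, and its Hausdorff and packing dimensions equal $s$. Since $W_{3j}\ge\operatorname{cap}(C)$ for every $j\ge3$, we have $W(A)=\infty$. ∎
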